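\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\len}{\mathsf{len}}
\newcommand{\load}{\mathsf{load}}
\newcommand{\spn}{\mathsf{span}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\sdp}{\mathsf{SDP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\phi}{\varphi}

\title{Stochastic planarization with constant distortion\\ and a core of linear size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sidiropoulos \cite{Sid10} proved that graphs of genus $g$ embed stochastically into planar graphs with distortion $O(\log g)$, and this bound is tight. We show that the entire loss is due to $O(g)$ vertices. Every graph of Euler genus $g$ embeds stochastically, with distortion bounded by an \emph{absolute constant}, into graphs that consist of a core with $O(g)$ vertices and edges, and a planar graph attached at each vertex of the core. The size of the core is optimal, and the embedding can be sampled in expected polynomial time.

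For many problems, a graph of genus $g$ is therefore no harder to handle, up to a constant factor, than a planar graph together with an arbitrary graph of size $O(g)$. Combined with the recent embedding of planar graphs into $L_1$, this shows that the Goemans--Linial relaxation of Sparsest Cut with general demands has integrality gap $\Theta(\sqrt{\log g})$ in genus $g$. The previous upper bound in terms of $g$ was $O(\log g)$.

For uniform demands we go beyond surfaces. We give polynomial-time $O(\sqrt{\log h})$-approximations for Sparsest Cut, vertex separators and treewidth in all $K_h$-minor-free graphs.
\end{abstract}

\section{Introduction}\label{sec:intro}

Many optimization problems have much better approximation algorithms on planar graphs than on general ones. It is natural to ask how quickly this advantage disappears when the input is drawn on a surface of genus $g$ instead of the plane.

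Stochastic embeddings answer this question for many problems at once. Indyk and Sidiropoulos \cite{IS07} embedded graphs of genus $g$ into random planar graphs with distortion $2^{O(g)}$. Borradaile, Lee and Sidiropoulos \cite{BLS09} reduced the distortion to $O(g^2)$ and proved a lower bound of $\Omega(\log g)$. Sidiropoulos \cite{Sid10} then obtained the matching upper bound.

The lower bound has little to do with surfaces. It holds already for an expander on $\Theta(g)$ vertices. On so small a graph there are better methods than planarization: exhaustive search often takes time $2^{O(g)}$, and semidefinite programming approximates Sparsest Cut within $O(\sqrt{\log g})$. One would like to know whether small graphs are the \emph{only} obstruction. Our main result says that they are.

\begin{theorem}[Planarization outside a core]\label{thm:main}
There is an absolute constant $C$ with the following property. Every graph $G$ of Euler genus at most $g$, where $g\geq 1$, has a stochastic embedding with distortion $C$ into graphs of the following form: a core with at most $Cg$ vertices and $Cg$ edges, and for each vertex $s$ of the core, a planar graph that meets the rest only in $s$. Given a drawing of $G$ on a surface of Euler genus $g$, the embedding can be sampled in expected polynomial time.
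\end{theorem}

The surface need not be orientable. Replacing the core by a random tree, using the theorem of Fakcharoenphol, Rao and Talwar \cite{FRT03}, recovers the result of \cite{Sid10}. The size of the core cannot be reduced, since a core with $k$ vertices forces distortion $\Omega(\log(g/k))$ (Lemma \ref{lem:lower}).

\subsection{Our techniques}

As in \cite{BLS09,Sid10}, we find a \emph{cut graph} $H$, whose removal leaves a planar graph, and we detach the rest of $G$ from $H$ by the peeling method of Lee and Sidiropoulos \cite{LS09}. What remains is the metric that $G$ induces on $H$. In \cite{Sid10} the cut graph is a union of shortest paths from a root \cite{EW05}. Such paths can run side by side at many scales, so their metric is not governed by their branch points.

We instead build $H$ by repeatedly adding the cheapest subgraph that creates a new homology class. An exchange argument shows that a new piece can approach the older ones only near two marked vertices. This refines the argument by which \cite{BLS09} bounds the dilation of a minimum cut graph by $O(g)$. Greedy constructions of cut graphs go back to Erickson and Har-Peled \cite{EH04}.

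It follows that a constant number of shortcuts preserves all distances between two given pieces, up to a constant factor. There may be $\Theta(g^2)$ pairs of pieces. We therefore peel with a retraction whose fibers are connected, due to Englert et al.~\cite{EGK14}. Euler's formula then shows that only $O(g)$ pairs need shortcuts.

\subsection{Applications}

\paragraph{Optimization}
Let $T$ be a set of terminals and $\mathcal P$ a family of partitions of $T$. Call a set of edges \emph{admissible} if the partition of $T$ given by its connected components belongs to $\mathcal P$. In a \emph{connection problem}, $\mathcal P$ is closed under merging classes, and we seek an admissible set of minimum length. In a \emph{separation problem}, $\mathcal P$ is closed under splitting classes, and we seek a set of minimum capacity whose complement is admissible. Steiner Forest and Group Steiner Tree are of the first kind, and Multicut is of the second. In these problems we allow disconnected inputs, zero lengths and infinite capacities.

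\begin{corollary}\label{cor:opt}
Suppose that a connection or separation problem has a polynomial-time $\alpha$-approximation on planar graphs. Then it has a randomized $O(\alpha)$-approximation on $n$-vertex graphs drawn with Euler genus $g$, running in time $2^{O(g)}n^{O(1)}$.
\end{corollary}

For Multicut, the planar algorithm of Tardos and Vazirani \cite{TV93} thus gives a ratio that is independent of $g$.

\paragraph{Sparsest Cut}
Here we are given capacities on the edges and arbitrary non-negative demands on pairs of vertices. The \emph{sparsity} of a cut is its capacity divided by the demand it separates, and $\opt$ is the least sparsity.

\begin{theorem}\label{thm:reduction}
Given a Sparsest Cut instance drawn with Euler genus $g$, one can compute in expected polynomial time a list of instances, each of which is planar or has $O(g)$ vertices. Every cut in one of them yields a cut of no larger sparsity in the original instance, and one of them has optimum $O(\opt)$.
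\end{theorem}

Planar instances have a constant-factor approximation in quasi-polynomial time \cite{CGKL21}, and $k$-vertex instances have an $O(\sqrt{\log k})$-approximation in polynomial time \cite{CNR25}. So a cut of sparsity $O(\sqrt{\log g})\cdot\opt$ can be found in quasi-polynomial time. With additional time $2^{O(g)}n^{O(1)}$, the factor becomes an absolute constant. The next theorem shows that the \emph{value} $\opt$ can be approximated within $O(\sqrt{\log g})$ in polynomial time, without a drawing.

\begin{theorem}\label{thm:gap}
For $g\geq 2$, the largest integrality gap of the Goemans--Linial semidefinite relaxation, over instances with general demands on graphs of Euler genus at most $g$, is $\Theta(\sqrt{\log g})$.
\end{theorem}

The upper bound uses the recent theorem that planar graphs embed into $L_1$ with constant distortion \cite{OAIa}. Together with \cite{LS10} or \cite{Sid10}, that theorem gives $O(\log g)$, which is the best possible bound for the linear relaxation. We use \cite{OAIa} only as an existence statement. To \emph{find} the cut in polynomial time by Theorem \ref{thm:reduction}, one needs a polynomial-time algorithm for the planar instances.

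\paragraph{Metric embeddings}
Write $c_1$ for the least distortion of an embedding into $L_1$. Again using \cite{OAIa}, we find that $c_1$ is determined by small subsets, for each individual graph.

\begin{corollary}\label{cor:local}
Every graph $G$ of Euler genus $g\geq1$ has a set $S$ of $O(g)$ vertices such that $c_1(V(G),d_G)=O(c_1(S,d_G))$.
\end{corollary}

\paragraph{Excluded minors}
For uniform demands, Lee and Sidiropoulos \cite{LS10} had already obtained an $O(\sqrt{\log g})$-approximation. For $K_h$-minor-free graphs, the best ratio in terms of $h$ that we know of is $O(\log h)$, from the padded decompositions of Conroy and Filtser \cite{CF25}. We improve it by a separate argument, in which a sparse cover provides a local substitute for the core.

\begin{theorem}\label{thm:minor}
On $K_h$-minor-free graphs, Sparsest Cut with uniform or product demands, sparsest vertex separator, and treewidth have randomized $O(\sqrt{\log h})$-approximation algorithms. Their running time is bounded by a polynomial that does not depend on $h$.
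\end{theorem}

A graph of treewidth $w$ excludes $K_{w+2}$. Theorem \ref{thm:minor} therefore contains the $O(\sqrt{\log n})$ bound of Arora, Rao and Vazirani \cite{ARV09}, and the $O(\sqrt{\log w})$ bound for treewidth of Feige, Hajiaghayi and Lee \cite{FHL08}. By \cite{OAIb}, the resulting bound on the Goemans--Linial gap for uniform demands is optimal up to a factor of $(\log\log h)^3$.

\subsection{Preliminaries}\label{sec:prelims}

Unless we say otherwise, graphs are finite and connected, and every edge $e$ has a length $\len(e)>0$. We write $d_G$ for the shortest-path metric, and $\len(H)$ for the total length of a subgraph $H$. All implied constants are absolute.

\paragraph{Graphs on surfaces}
A closed surface $\Sigma$ has \emph{Euler genus} $g$ if its Euler characteristic is $2-g$. The Euler genus of a graph is the least Euler genus of a surface on which it can be drawn. It is at most twice the orientable genus, and it does not increase under taking minors. A simple graph with $N$ vertices and Euler genus $g$ has at most $3N+3g$ edges. Every drawing can be made cellular without increasing the genus, and we assume that this has been done. See \cite{MT01} for these facts.

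An \emph{even subgraph} is a set of edges that meets every vertex an even number of times. Each even subgraph has a class in $H_1(\Sigma;\F_2)\cong\F_2^g$, and all classes occur. By linear algebra we can compute labels $\omega:E(G)\to\F_2^g$ such that the class of an even subgraph $Z$ is $\omega(Z)=\sum_{e\in Z}\omega(e)$. We write $\spn(H)$ for the space of classes of the even subgraphs of $H$.

\paragraph{Metric embeddings}
A \emph{stochastic embedding} of $G$ with distortion $D$ is a random graph $\Gamma$ with a map $\phi:V(G)\to V(\Gamma)$ that never decreases distances, such that $\E\, d_\Gamma(\phi(u),\phi(v))\leq D\, d_G(u,v)$ for all $u,v$. It suffices to prove the upper bound $D\,\len(uv)$ for every edge $uv$.

A \emph{$k$-host} of $G$ consists of a graph $\Gamma$ and maps $\phi:V(G)\to V(\Gamma)$ and $\pi:V(\Gamma)\to V(G)$, subject to two conditions.
\begin{description}
\item{(i)} $\Gamma$ is the union of a \emph{core} $K$, with $V(K)\subseteq V(G)$ and at most $k$ vertices and $k$ edges, and of disjoint planar graphs $P_s$, $s\in V(K)$, where $P_s$ meets $K$ exactly in $s$.
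\item{(ii)} $\pi\circ\phi$ is the identity, $\pi$ fixes $V(K)$, and $\len(ab)\geq d_G(\pi(a),\pi(b))$ for every edge $ab$ of $\Gamma$.
\end{description}
By (ii), $\phi$ never decreases distances. We call $K$ and the graphs $P_s$ the \emph{summands} of $\Gamma$. For a summand $Q$, let $r_Q(a)$ be the vertex of $Q$ nearest to $a$. By the triangle inequality, every pseudometric $\tau$ on $V(\Gamma)$ satisfies
\begin{equation}\label{eq:summands}
\tau(a,b)\leq\sum_Q\tau(r_Q(a),r_Q(b)),
\end{equation}
with equality for $\tau=d_\Gamma$.

The proof of Theorem \ref{thm:main} uses one result from metric geometry.

\begin{theorem}[\cite{KPR93,Rao99}]\label{thm:KPR}
There is a constant $\beta\geq1$ such that for every planar graph and every $\Delta>0$, one can sample in polynomial time a partition of the vertices into sets of diameter at most $\Delta$ that cuts each edge $e$ with probability at most $\beta\,\len(e)/\Delta$.
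\end{theorem}

\subsection{Organization}
Section \ref{sec:homology} constructs the cut graph, and Section \ref{sec:retract} retracts $G$ onto it. Section \ref{sec:core} builds the core. Theorem \ref{thm:main} and its optimality are proved in Section \ref{sec:planarization}, and its consequences in Section \ref{sec:cuts}. Section \ref{sec:minor} proves Theorem \ref{thm:minor}.

\section{Homology generators}\label{sec:homology}

Fix a vertex $r$, and let $H_0$ be the graph consisting of $r$ alone. As long as $\spn(H_{i-1})\neq\F_2^g$, let $H_i$ be a connected subgraph of $G$ of minimum length subject to
\[
H_i\supseteq H_{i-1}\qquad\text{and}\qquad\spn(H_i)\neq\spn(H_{i-1}).
\]
The process stops after $t\leq g$ steps. Put $H=H_t$ and $X=V(H)$. Let $V_0=\{r\}$ and $V_i=V(H_i)\setminus V(H_{i-1})$.

\begin{lemma}\label{lem:planar}
The graph $G-X$ is planar.
\end{lemma}
\begin{proof}
A cycle of $G-X$ is disjoint from $H$, so it has intersection number $0$ modulo $2$ with every homology class of $\Sigma$. Hence the intersection form vanishes on a regular neighborhood of $G-X$. This neighborhood therefore contains no handle and no M\"obius band, and each of its components is a sphere with holes.
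\end{proof}

An \emph{ear} of $H_{i-1}$ is a path that meets $H_{i-1}$ exactly in its two ends. A \emph{lollipop} is a path, possibly trivial, from a vertex of $H_{i-1}$ to a vertex $w$, together with a cycle through $w$. The path, the cycle and $H_{i-1}$ are otherwise disjoint.

\begin{lemma}\label{lem:shape}
$H_i$ is obtained from $H_{i-1}$ by adding an ear or a lollipop, and it can be computed in polynomial time.
\end{lemma}
\begin{proof}
Let $U=\spn(H_{i-1})$. Adding one vector to the labels of all edges at a vertex does not change the label of any even subgraph. By such changes we can make the labels vanish on a spanning tree of $H_{i-1}$. All labels on $H_{i-1}$ then lie in $U$. Contract $H_{i-1}$ to a vertex $o$, keeping all other edges, and read the labels modulo $U$. The new edges of $H_i$ form a shortest connected subgraph that contains $o$ and a cycle with non-zero label. By minimality, this subgraph is such a cycle together with a path joining it to $o$. This proves the first claim.

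To find it, minimize over $w$ the distance from $o$ to $w$ plus the length of a shortest closed walk through $w$ with non-zero label. The minimum is at most the optimal length, and the union of the path and the walk is feasible. The walk is found by computing, for each coordinate of $\F_2^g/U$, a shortest path in the corresponding two-sheeted cover.
\end{proof}

Let $B_i$ be the set of ends of the ear, or of the path of the lollipop, added in step $i$, and let $B_0=\{r\}$. Thus $|B_i|\leq 2$. Each $V_i$ is empty or connected in $H$. Every vertex of $V_i\setminus B_i$ has degree two in $H_i$, and every vertex of $H_{i-1}$ that gains an edge in step $i$ belongs to $B_i$. The following property is the reason for the greedy choice.

\begin{lemma}[Exchange Lemma]\label{lem:exchange}
For every $y\in V_i$ and $x\in V(H_i)$,
\[
d_H(y,B_i\cup\{x\})\leq d_G(x,y).
\]
\end{lemma}
\begin{proof}
We may assume that $y\notin B_i\cup\{x\}$, so $i\geq 1$. Walk from $y$ in each of the two directions in $H_i$ until $B_i\cup\{x\}$ is first reached. This gives edge-disjoint paths $R_1,R_2$, whose edges and interior vertices are not in $H_{i-1}$. Let $Q$ be a shortest path from $y$ to $x$ in $G$. Add to $H_i$ an auxiliary edge $q=yx$ with the length and the label of $Q$. The interior vertices of $R_j$ have degree two in $H_i+q$, so an even subgraph contains all of $R_j$ or none of its edges.

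Let $U=\spn(H_{i-1})$. We claim that for some $j$, one even subgraph of $H_i+q$ contains $R_j$, and another avoids $R_j$ and has its label outside $U$.

Take an even subgraph $Z$ of $H_i$ with $\omega(Z)\notin U$. It contains both of $R_1,R_2$ or neither, since $y$ has degree two in $H_i$. Let $Z'$ consist of $q$ and a path from $y$ to $x$ in $H_i$. It contains exactly one of them, say $R_1$. If $Z$ contains neither, then $j=1$ works. If $Z$ contains both, then $Z'$ avoids $R_2$ and $Z+Z'$ avoids $R_1$. The labels of these two subgraphs add up to $\omega(Z)$, so one of them is outside $U$. This proves the claim.

Delete the edges and the interior vertices of $R_j$ from $H_i+q$. The graph remains connected, because $R_j$ lay on a cycle. Now replace $q$ by $Q$. We obtain a connected subgraph of $G$ that contains $H_{i-1}$ and has an even subgraph with label outside $U$. Its length is at most $\len(H_i)-\len(R_j)+d_G(x,y)$. The minimality of $H_i$ gives $\len(R_j)\leq d_G(x,y)$.
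\end{proof}

\section{Connected retractions}\label{sec:retract}

Form a graph $G^\circ$ from $G-X$ as follows. For each edge $xv$ of $G$ with $x\in X$ and $v\notin X$, attach a new leaf to $v$ by an edge of length $\len(xv)$. We call this leaf a \emph{port} of $x$, and we let $L$ be the set of all ports. Let $\pi:V(G^\circ)\to V(G)$ send each port of $x$ to $x$ and fix all other vertices. By Lemma \ref{lem:planar}, $G^\circ$ is planar. It may be disconnected, but each component contains a port. Write $d^\circ$ for its metric.

The next construction is that of Englert et al.~\cite{EGK14}; see also \cite{LMM15}. We give the analysis in the form that we need.

\begin{lemma}\label{lem:retract}
One can sample in expected polynomial time a map $f:V(G^\circ)\to L$ that fixes $L$ and has connected fibers, such that every edge $uv$ of $G^\circ$ satisfies
\[
\E\Big[\big(d^\circ(u,f(u))+d^\circ(v,f(v))\big)\cdot\mathbf 1_{f(u)\neq f(v)}\Big]=O(\len(uv)).
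\]
\end{lemma}
\begin{proof}
Scale so that the shortest edge has length $1$. In round $0$, assign each port to itself. In round $i\geq1$, sample a fresh partition from Theorem \ref{thm:KPR} with $\Delta=2^i$. Consider the components formed by the uncut edges on the unassigned vertices. If an uncut edge joins such a component to a vertex $a$ assigned in an earlier round, choose one such $a$ and assign the whole component to $f(a)$.

The fibers remain connected. Let $T(u)$ be the round in which $u$ is assigned. By induction, $d^\circ(u,f(u))\leq 2^{T(u)+1}$.

Put $A(u)=d^\circ(u,L)$. If a fixed shortest path from $u$ to $L$ is uncut in round $j$, then $u$ is assigned by the end of that round. Whatever happened earlier, this fails with probability at most $\beta A(u)/2^j$, which is at most $1/4$ once $2^j\geq4\beta A(u)$. Summing a geometric series, we get for every $i\geq0$
\begin{equation}\label{eq:cond}
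\E\big[d^\circ(u,f(u))\mid\text{the first $i$ rounds}\big]=O(2^i+A(u)).
\end{equation}
The same estimate bounds the expected number of rounds.

Let $uv$ be an edge of length $\lambda$, and put $A=\min\{A(u),A(v)\}$. If $A\leq\lambda$, apply \eqref{eq:cond} with $i=0$. Otherwise $u$ and $v$ are not ports, and $A(u),A(v)\leq2A$. Let $\mathcal E_i$ be the event that both are unassigned at the start of round $i$ and that $uv$ is cut in round $i$. Then
\[
\Pr[\mathcal E_i]\leq\Pr[T(u)\geq i]\cdot\frac{\beta\lambda}{2^i}\leq\frac{4\beta A}{2^i}\cdot\frac{\beta\lambda}{2^i}.
\]
If $f(u)\neq f(v)$, then $\mathcal E_i$ holds for $i=\min\{T(u),T(v)\}$, and this $i$ satisfies $2^{i+1}\geq A$. By \eqref{eq:cond}, the expectation in the lemma is at most
\[
\sum_{i:\,2^{i+1}\geq A}O(2^i)\cdot\frac{4\beta^2A\lambda}{4^i}=O(\lambda).\qedhere
\]
\end{proof}

Define $F:V(G)\to X$ by $F(x)=x$ for $x\in X$, and $F(v)=\pi(f(v))$ otherwise. For $i\leq j$, call the pair $(i,j)$ \emph{active} if some edge $uv$ of $G$ has $F(u)\in V_i$ and $F(v)\in V_j$.

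\begin{lemma}\label{lem:active}
For every outcome of $f$, there are $O(g)$ active pairs.
\end{lemma}
\begin{proof}
The fibers of $F$ are connected in $G$, and so is each non-empty $V_i$. Hence the non-empty sets $F^{-1}(V_i)$ partition $G$ into at most $g+1$ connected sets. Contracting them gives a graph of Euler genus at most $g$, which has at most $3(g+1)+3g$ adjacent pairs. There are at most $g+1$ further pairs with $i=j$.
\end{proof}

\section{Embedding the cut graph into a small core}\label{sec:core}

Fix an outcome of $f$. If $V_i$ is non-empty and $b$ is a vertex, let $p_i(b)$ be a vertex of $V_i$ nearest to $b$ in $G$. For each active pair $(i,j)$, put
\[
S_{ij}=B_i\cup B_j\cup\{p_i(b):b\in B_j\}.
\]
This set has at most six elements. Let $S\subseteq X$ be the union of all the sets $S_{ij}$ and all the sets $B_i$. By Lemma \ref{lem:active}, $|S|=O(g)$.

Every vertex of $X\setminus S$ has degree two in $H$. So the edges of $H$ split into \emph{threads}: paths or cycles with their ends in $S$ and no other vertex in $S$. Each greedy step adds one to the dimension of the cycle space, so there are $|S|-1+t=O(g)$ threads. We modify $H$ in two steps.

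\begin{description}
\item{\textbf{Shortcut step:}} For each active pair $(i,j)$, join every two vertices of $S_{ij}$ by a new edge whose length is their distance in $G$. Call the resulting graph $H'$.

\item{\textbf{Cutting step:}} In each thread, delete one edge, chosen with probability proportional to its length. If the ends of the thread are distinct, join them by a new edge as long as the whole thread. Call the resulting graph $H''$.
\end{description}

Let $K$ be the graph on $S$ formed by the new edges of the two steps. It has $O(g)$ vertices and edges, and $H''$ consists of $K$ with pendant paths.

\subsection{Bounding the distortion}

\begin{lemma}\label{lem:core}
Let $uv$ be an edge of $G$, and let $x=F(u)$ and $y=F(v)$. Then $\E\,d_{H''}(x,y)\leq33\,d_G(x,y)$, where the expectation is over the cutting step.
\end{lemma}
\begin{proof}
Put $\delta=d_G(x,y)$. We first show that $d_{H'}(x,y)\leq11\delta$. We may assume that $x\in V_i$ and $y\in V_j$ with $i\leq j$. The pair $(i,j)$ is active.

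By Lemma \ref{lem:exchange}, either $d_H(x,y)\leq\delta$ and we are done, or some $b\in B_j$ has $d_H(y,b)\leq\delta$. In the second case $d_G(x,b)\leq2\delta$. The vertex $p=p_i(b)$ is at least as close to $b$ as $x$ is, so $d_G(x,p)\leq4\delta$. Apply Lemma \ref{lem:exchange} again, now to $x\in V_i$ and $p\in V(H_i)$. We obtain $b'\in B_i\cup\{p\}$ with $d_H(x,b')\leq4\delta$. Both $b$ and $b'$ belong to $S_{ij}$, so $d_{H'}(b',b)=d_G(b',b)\leq6\delta$. Altogether
\[
d_{H'}(x,y)\leq4\delta+6\delta+\delta=11\delta.
\]

Now let $e$ be an edge of a thread of length $\lambda$. It is deleted with probability $\len(e)/\lambda$, and in that case its ends are at distance at most $2\lambda$ in $H''$. Their expected distance is therefore at most $3\,\len(e)$. Shortcuts are never deleted. Summing along a shortest path of $H'$ proves the lemma.
\end{proof}

\section{Planarization}\label{sec:planarization}

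\begin{proof}[Proof of Theorem \ref{thm:main}]
We construct a random $O(g)$-host. Sample $f$ and then $H''$. For each port $\ell$, take a copy $G_\ell$ of the component of $G^\circ$ containing $\ell$, and identify the vertex $\ell$ of this copy with the vertex $\pi(\ell)$ of $H''$. Let $\Gamma$ be the resulting graph. The part of $\Gamma$ that hangs from a vertex of $K$ is made of planar graphs glued at single vertices in a tree-like way, so it is planar.

Let $\pi$ be the identity on $X$, and define it on each $G_\ell$ as in Section \ref{sec:retract}. Let $\phi(x)=x$ for $x\in X$. For $v\notin X$, let $\phi(v)$ be the copy of $v$ in $G_{f(v)}$. Both conditions in the definition of a host hold.

Let $uv$ be an edge of $G$ of length $\lambda$. If $u,v\in X$, Lemma \ref{lem:core} bounds the expected distance of their images by $33\lambda$. Otherwise $uv$ corresponds to an edge $u'v'$ of $G^\circ$, in which an end in $X$ is replaced by its port. Then $\phi(u)$ is the copy of $u'$ in $G_{f(u')}$, and likewise for $v$. If $f(u')=f(v')$, the images are at distance at most $\lambda$. If not, put
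\[
D=d^\circ(u',f(u'))+d^\circ(v',f(v')).
\]
We have $d_\Gamma(\phi(u),\phi(v))\leq D+d_{H''}(F(u),F(v))$ and $d_G(F(u),F(v))\leq D+\lambda$. Lemmas \ref{lem:core} and \ref{lem:retract} give
\[
\E\,d_\Gamma(\phi(u),\phi(v))\leq33\lambda+34\,\E\big[D\cdot\mathbf 1_{f(u')\neq f(v')}\big]=O(\lambda).
\]
The running time follows from Lemmas \ref{lem:shape} and \ref{lem:retract}.
\end{proof}

From now on $C$ denotes a constant for which this proof gives a $Cg$-host with distortion $C$. The next lemma extends the lower bound of \cite{BLS09}.

\begin{lemma}\label{lem:lower}
Let $1\leq k\leq g$. Some graph of Euler genus at most $g$ requires distortion $\Omega(\log(g/k))$ in every stochastic embedding into graphs that become planar after deleting $k$ vertices.
\end{lemma}
\begin{proof}
We may assume that $g/k$ is large. Let $G$ be a cubic expander with unit lengths, with $n=\Theta(g)$ vertices and at most $g$ edges. Its Euler genus is at most $g$. Let $\phi$ map it without contraction into a graph $\Gamma$, where $\Gamma-S$ is planar and $|S|\leq k$. Put $R=\frac18\log_2(n/k)$. A subset of $\Gamma$ of diameter at most $2R$ contains at most $3\cdot2^{2R}=3(n/k)^{1/4}$ images.

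Form one part from the vertices whose distance to $S$ is at most a uniformly random threshold in $[0,R]$. Partition the other vertices by Theorem \ref{thm:KPR}, applied to $\Gamma-S$ with $\Delta=2R$. Each part contains at most $3k(n/k)^{1/4}\leq n/2$ images, so a constant fraction of the edges of $G$ are always cut. On the other hand, two vertices at distance $\delta$ in $\Gamma$ are separated with probability $O(\delta/R)$. The average stretch of an edge of $G$ is therefore $\Omega(R)$, for every such $\phi$.
\end{proof}

\section{From distances to cuts}\label{sec:cuts}

The \emph{capacity} of a partition is the total capacity of the edges between its parts. The following lemma applies the duality between distances and capacities of R\"acke \cite{Rac08}, in the general form observed by Andersen and Feige \cite{AF09}.

\begin{lemma}\label{lem:capacity}
Given a drawing of $G$ and positive capacities $c$, one can compute in expected polynomial time a list of $Cg$-hosts with capacities, with the following properties.
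\begin{description}
\item{(a)} For every host, pulling back a partition of its vertices by $\phi$ does not increase the capacity.
\item{(b)} For every partition of $V(G)$, there is a host in the list for which pulling back by $\pi$ multiplies the capacity by at most $8C$.
\end{description}
\end{lemma}
\begin{proof}
Let $\Gamma$ be a host for some choice of lengths. Route each edge $uv$ of $G$ along a shortest path from $\phi(u)$ to $\phi(v)$, and give each edge of $\Gamma$ the total capacity routed through it. This ensures (a). Next, route each edge $ab$ of $\Gamma$ along a shortest path from $\pi(a)$ to $\pi(b)$ in $G$, and let $\load(e)$ be the total capacity routed through $e$. The pullback of a partition by $\pi$ has capacity at most the total load of the edges that the partition cuts. By condition (ii) and Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:load}
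\sum_e\load(e)\len(e)\leq\sum_{uv\in E(G)}c(uv)\,d_\Gamma(\phi(u),\phi(v))\leq2C\sum_ec(e)\len(e).
\end{equation}

Let $m=|E(G)|\geq2$. Start with $y(e)=0$ for all $e$, and repeat the following $\lceil2m\ln m\rceil$ times. Set $\len(e)=\exp(y(e))/c(e)$, and sample hosts until \eqref{eq:load} holds. Add this host to the list with weight $\theta=1/\max_e(\load(e)/c(e))$. Increase each $y(e)$ by $\theta\,\load(e)/c(e)$.

Since $\exp(z)\leq1+2z$ on $[0,1]$, a step multiplies $\sum_e\exp(y(e))$ by at most $1+4C\theta$. At the end, $\max_ey(e)\leq\ln m+4CW$, where $W$ is the sum of the weights. Each step increases some $y(e)$ by $1$, so also $\max_ey(e)\geq2\ln m$. Hence $\max_ey(e)\leq8CW$. The weighted average of $\load(e)$ is thus at most $8C\,c(e)$ for every $e$, which gives (b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:opt}]
Place the terminals in a host by $\phi$. For a connection problem, a random host has expected optimum at most $C$ times that of $G$. A solution in the host projects under $\pi$ to a solution in $G$ of no larger length. For a separation problem, use all the hosts of Lemma \ref{lem:capacity}. One of them has optimum at most $8C$ times that of $G$ by (b), and solutions pull back to $G$ by (a).

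In a host, try each of the $2^{O(g)}$ sets of core edges as the part of the solution inside the core. For a connection problem, delete the other core edges and replace the chosen ones by a spanning forest of length zero. For a separation problem, delete the chosen edges and replace the other core edges by a spanning forest of infinite capacity. What remains is a forest with planar graphs attached at single vertices. It is planar, so the given algorithm applies. Return the best solution found.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Take the hosts of Lemma \ref{lem:capacity}, and move the demands to them by $\phi$. By (a), a cut in a host yields a cut of no larger sparsity in $G$. By (b), and since $\pi\circ\phi$ is the identity, some host has optimum at most $8C\cdot\opt$.

For every summand $Q$ of every host, move the demands to $Q$ by $r_Q$, and put this instance in the list. A cut $U$ of $Q$ has the same capacity and separated demand as the cut $r_Q^{-1}(U)$ of the host. Conversely, let $U$ be a cut of the host. The capacities of the cuts $U\cap V(Q)$ add up to the capacity of $U$. By \eqref{eq:summands}, their separated demands add up to at least that of $U$. One of them therefore has sparsity at most that of $U$.
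\end{proof}

\subsection{Embeddings into $L_1$}

A pseudometric $\rho$ has \emph{negative type} if $\rho(x,y)=\|v_x-v_y\|_2^2$ for some vectors $v_x$. For capacities $c$ and demands $w$, the Goemans--Linial relaxation minimizes
\[
\sum_{xy\in E(G)}c(xy)\rho(x,y)\Big/\sum_{\{x,y\}}w(x,y)\rho(x,y)
\]
over all such $\rho$. The minimum of the same ratio over $L_1$ pseudometrics is $\opt$ \cite{LLR95}. We use three known results.
\begin{description}
\item{(A)} Every planar graph metric embeds into $L_1$ with distortion $O(1)$ \cite{OAIa}.
\item{(B)} Every $k$-point metric of negative type embeds into Hilbert space, and hence into $L_1$, with distortion $O(\sqrt{\log k})$ \cite{CNR25}.
\item{(C)} The Goemans--Linial gap on $k$ vertices is $\Omega(\sqrt{\log k})$ \cite{NY18}.
\end{description}

\begin{lemma}\label{lem:transfer}
Let $\rho\leq d_G$ be a pseudometric on $V(G)$, and let $D$ be at least the constant in (A). Suppose that every set of at most $Cg$ vertices carries an $L_1$ pseudometric between $\rho$ and $D\,d_G$. Then $V(G)$ carries an $L_1$ pseudometric between $\rho$ and $CD\,d_G$.
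\end{lemma}
\begin{proof}
Let $\Gamma$ be a $Cg$-host. Each summand $Q$ carries an $L_1$ pseudometric $\sigma_Q$ with
\[
\rho(\pi(a),\pi(b))\leq\sigma_Q(a,b)\leq D\,d_Q(a,b).
\]
For the core this follows from the hypothesis, and for the planar summands from (A). In both cases we use $d_Q(a,b)\geq d_G(\pi(a),\pi(b))$. Put $\sigma_\Gamma(a,b)=\sum_Q\sigma_Q(r_Q(a),r_Q(b))$. By \eqref{eq:summands},
\[
\rho(u,v)\leq\sigma_\Gamma(\phi(u),\phi(v))\leq D\,d_\Gamma(\phi(u),\phi(v)).
\]
Now average over the random host. The $L_1$ pseudometrics on $V(G)$ form a closed convex cone, so the average is one of them.
\end{proof}

Corollary \ref{cor:local} is the case $\rho=d_G$.

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $\rho$ be an optimal solution of the relaxation. After adding an arbitrarily small multiple of the discrete metric, we may assume that $\rho$ is a metric. Give each edge $xy$ the length $\rho(x,y)$. Then $\rho\leq d_G$, with equality on the edges. By (B), Lemma \ref{lem:transfer} applies with $D=O(\sqrt{\log g})$. The resulting $L_1$ pseudometric is at least $\rho$ on all pairs and at most $CD\rho$ on the edges. So the gap is at most $CD$.

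For the lower bound, apply (C) with $k=\lfloor\sqrt g\rfloor$. Every graph on $k$ vertices has Euler genus at most $k^2$.
\end{proof}

\section{Excluded minors}\label{sec:minor}

At a single scale, each ball of a $K_h$-minor-free graph can be represented by $h^{O(1)}$ points. This follows from the sparse covers of Conroy and Filtser.

\begin{theorem}[\cite{CF25}]\label{thm:cover}
There is a constant $b$ with the following property. For every $K_h$-minor-free graph $G$ with edge lengths and every $\Delta>0$, one can compute in polynomial time a family of vertex sets of $d_G$-diameter at most $\Delta$, such that every ball of radius $\Delta/b$ lies in one of the sets, and every vertex lies in at most $h^b$ of them.
\end{theorem}

We combine this with the chaining argument of Arora, Rao and Vazirani \cite{ARV09}, in the version with Gaussian maxima given by Barak and Steurer \cite{BS16}. Local forms of that argument are also central to \cite{CNR25}. Our change is to take the maxima over representatives of the cover. Below, $\E_\mu$ is the expectation over independent vertices $x,y$ with law $\mu$.

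\begin{lemma}\label{lem:line}
Let $G$ be $K_h$-minor-free, with $h\geq3$. Let $\mu$ be a probability measure on $V(G)$, and $\rho$ a pseudometric of negative type on $V(G)$. In expected polynomial time one can find $\psi:V(G)\to\mathbb R$ such that $|\psi(x)-\psi(y)|\leq\rho(x,y)$ for every edge $xy$, and
\[
\E_\mu|\psi(x)-\psi(y)|=\Omega\big(1/\sqrt{\log h}\big)\cdot\E_\mu\rho(x,y).
\]
\end{lemma}
\begin{proof}
Contract the edges on which $\rho$ vanishes, and scale so that $\E_\mu\rho=1$. Write $\rho(x,y)=\|v_x-v_y\|^2$. Let $d\geq\rho$ be the shortest-path metric for the edge lengths $\rho$.

Suppose first that a $\rho$-ball $B$ of radius $1/4$ has measure at least $1/4$. Take $\psi(x)=\rho(x,B)$. Then $1\leq2\,\E_\mu\psi(x)+1/2$, so $\E_\mu|\psi(x)-\psi(y)|\geq\mu(B)\,\E_\mu\psi(x)\geq1/16$.

We may therefore assume that $\rho(x,y)>1/4$ with probability at least $3/4$. Let $\xi$ be a standard Gaussian vector, and put $Y_x=\langle\xi,v_x\rangle$. A standard normal variable exceeds $1$ with probability more than $0.15$, so
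\begin{equation}\label{eq:spread}
\Pr_{\xi,x,y}[Y_y-Y_x\geq1/2]\geq1/10.
\end{equation}

\emph{Representatives.}
Put $\eta=1/6400$, and apply Theorem \ref{thm:cover} to $d$ with $\Delta=\eta^2$. Let
\[
R=\eta^2/b,\qquad J=\big\lceil\sqrt{2b\ln h}\,\big\rceil,\qquad\delta=R/J.
\]
Fix a representative vertex in each set of the cover. For each $y$, choose a set that contains the $d$-ball of radius $R$ around $y$, and let $w_y$ be the vector of its representative. If $d(x,y)\leq R$, then the set chosen for $y$ contains $x$. So, for fixed $x$, these vectors $w_y$ take at most $h^b$ values, and each satisfies $\|w_y-v_x\|\leq\eta$. For $0\leq j\leq J$, define
\[
T_j(x)=\max_{y:\,d(x,y)\leq j\delta}\langle\xi,w_y-v_x\rangle,\qquad m_j(x)=\E_\xi T_j(x).
\]
The standard bound for a maximum of Gaussian variables and the Gaussian Poincar\'e inequality give
\begin{equation}\label{eq:gauss}
0\leq m_j(x)\leq\eta J,\qquad\E_\xi|T_j(x)-m_j(x)|\leq\eta.
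\end{equation}

\emph{Chaining.}
Call a pair $\{x,y\}$ \emph{stretched} if $d(x,y)\leq\delta$ and $|Y_x-Y_y|\geq1/2$. Scan the stretched pairs in an order fixed in advance. Give each the largest weight $M(x,y)$ for which the total weight at every vertex $z$ remains at most $\mu(z)$. Let $|M|$ be the sum of the weights, and let $Z$ be the set of vertices $z$ at which the total equals $\mu(z)$. Then $Z$ meets every stretched pair, and $\mu(Z)\leq2|M|$.

Orient each stretched pair as $(x,y)$ with $Y_y>Y_x$. For $j<J$, it satisfies
\[
T_{j+1}(x)\geq T_j(y)+Y_y-Y_x\geq T_j(y)+1/2.
\]
Also $T_{j+1}\geq T_j$ at every vertex. Hence
\[
\sum_x\mu(x)\big(T_{j+1}(x)-T_j(x)\big)\geq\frac{|M|}2+\sum_{(x,y)}M(x,y)\big(T_j(y)-T_j(x)\big).
\]
By \eqref{eq:gauss}, replacing $T_j$ by $m_j$ in the last sum changes its expectation by at most $\eta$. After this replacement the sum has mean zero, because $\xi\mapsto-\xi$ preserves the weights and reverses every pair. Thus
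\[
\sum_x\mu(x)\big(m_{j+1}(x)-m_j(x)\big)\geq\tfrac12\E|M|-\eta.
\]
Summing over $j<J$ and using \eqref{eq:gauss}, we get $\E|M|\leq4\eta$. Therefore $\E\,\mu(Z)\leq8\eta=1/800$.

\emph{The function.}
Choose a vertex $a$ with law $\mu$, and put
\[
A=\{x\notin Z:Y_x\leq Y_a\},\qquad\psi(x)=\min\{\delta,d(x,A)\},
\]
with $\psi\equiv\delta$ if $A$ is empty. This function has the required bound on the edges. If $x,y\notin Z$ and $Y_x\leq Y_a\leq Y_y-1/2$, then $\psi(x)=0$. Moreover $\psi(y)=\delta$, since $y$ forms no stretched pair with a vertex of $A$. By the symmetry between $x$ and $a$, the Cauchy--Schwarz inequality and \eqref{eq:spread},
\[
\Pr[Y_x\leq Y_a\leq Y_y-\tfrac12]\geq\tfrac12\Pr[\max\{Y_x,Y_a\}\leq Y_y-\tfrac12]\geq\tfrac1{200}.
\]
The probability that $x$ or $y$ lies in $Z$ is at most $1/400$. So $\E_\mu|\psi(x)-\psi(y)|$ has expectation at least $\delta/400$ over $\xi$ and $a$. It never exceeds $\delta$, so it is at least $\delta/800$ with constant probability. We repeat until this happens.
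\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:minor}]
For Sparsest Cut with demands $\mu(x)\mu(y)$, apply Lemma \ref{lem:line} to a solution of the Goemans--Linial relaxation, and return the best cut of the form $\{\psi\leq z\}$.

A vertex separator is a partition $(A,S,B)$ of $V(G)$ with no edge between $A$ and $B$. Following \cite{FHL08}, its sparsity is $|S|/(\mu(A\cup S)\mu(B\cup S))$. Let $\opt$ be the least sparsity. Let $\sdp$ be the minimum of $\sum_xs_x/\E_\mu\rho$, over $\rho$ of negative type and $s\geq0$ with $\rho(x,y)\leq s_x+s_y$ on every edge.

Given a separator, let $s$ be the indicator of $S$. Let $\rho$ be $0$ within $A$, within $B$ and on the diagonal, and $1$ elsewhere. This solution is feasible, and $\mu(A\cup S)\mu(B\cup S)\leq\E_\mu\rho+|S|\max_x\mu(x)$. Hence
\[
1/\opt\leq1/\sdp+\max_x\mu(x).
\]
The separator with $A=\emptyset$ and $S=\{x\}$ has sparsity $1/\mu(x)$. It therefore suffices to find a separator of sparsity $O(\sqrt{\log h})\cdot\sdp$.

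Apply Lemma \ref{lem:line} to an optimal $(\rho,s)$. The intervals $[\psi(x)-s_x,\psi(x)+s_x]$ of adjacent vertices intersect. For $z\in\mathbb R$, let $A_z$, $S_z$, $B_z$ be the vertices whose intervals lie to the left of $z$, contain $z$, and lie to the right of $z$. These sets form a separator, and
\[
\int|S_z|\,dz=2\sum_xs_x,\qquad\int\mu(A_z\cup S_z)\,\mu(B_z\cup S_z)\,dz\geq\tfrac12\E_\mu|\psi(x)-\psi(y)|.
\]
Some $z$ therefore gives the required sparsity.

Finally, an $\alpha$-approximation for sparsest vertex separator, for all measures on all induced subgraphs, yields an $O(\alpha)$-approximation for treewidth \cite{BGHK95,FHL08}. Induced subgraphs remain $K_h$-minor-free. If $h$ is not known, we try every value up to $n+1$, with a polynomial time limit for each, and keep the best result.
\end{proof}

\begin{thebibliography}{BGHK95}

\bibitem[AF09]{AF09} R.~Andersen and U.~Feige. Interchanging distance and capacity in probabilistic mappings. Preprint, 2009.

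\bibitem[ARV09]{ARV09} S.~Arora, S.~Rao, and U.~Vazirani. Expander flows, geometric embeddings and graph partitioning. \emph{J. ACM} 56, 2009.

\bibitem[BS16]{BS16} B.~Barak and D.~Steurer. Proofs, beliefs, and algorithms through the lens of sum-of-squares. Lecture notes, 2016.

\bibitem[BGHK95]{BGHK95} H.~Bodlaender, J.~Gilbert, H.~Hafsteinsson, and T.~Kloks. Approximating treewidth, pathwidth, frontsize, and shortest elimination tree. \emph{J. Algorithms} 18, 1995.

\bibitem[BLS09]{BLS09} G.~Borradaile, J.~R. Lee, and A.~Sidiropoulos. Randomly removing $g$ handles at once. \emph{SoCG}, 2009. arXiv:1003.1426.

\bibitem[CNR25]{CNR25} A.~Chang, A.~Naor, and K.~Ren. Random zero sets with local growth guarantees. Extended abstract: Optimal rounding for Sparsest Cut, \emph{STOC}, 2025.

\bibitem[CGKL21]{CGKL21} V.~Cohen-Addad, A.~Gupta, P.~Klein, and J.~Li. A quasipolynomial $(2+\varepsilon)$-approximation for planar sparsest cut. \emph{STOC}, 2021.

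\bibitem[CF25]{CF25} J.~Conroy and A.~Filtser. How to protect yourself from threatening skeletons: optimal padded decompositions for minor-free graphs. \emph{STOC}, 2025.

\bibitem[EGK+14]{EGK14} M.~Englert, A.~Gupta, R.~Krauthgamer, H.~R\"acke, I.~Talgam-Cohen, and K.~Talwar. Vertex sparsifiers: new results from old techniques. \emph{SIAM J. Comput.} 43, 2014.

\bibitem[EH04]{EH04} J.~Erickson and S.~Har-Peled. Optimally cutting a surface into a disk. \emph{Discrete Comput. Geom.} 31, 2004.

\bibitem[EW05]{EW05} J.~Erickson and K.~Whittlesey. Greedy optimal homotopy and homology generators. \emph{SODA}, 2005.

\bibitem[FRT03]{FRT03} J.~Fakcharoenphol, S.~Rao, and K.~Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{STOC}, 2003.

\bibitem[FHL08]{FHL08} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.} 38, 2008.

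\bibitem[IS07]{IS07} P.~Indyk and A.~Sidiropoulos. Probabilistic embeddings of bounded genus graphs into planar graphs. \emph{SoCG}, 2007.

\bibitem[KPR93]{KPR93} P.~Klein, S.~Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. \emph{STOC}, 1993.

\bibitem[LMM15]{LMM15} J.~R. Lee, M.~Mendel, and M.~Moharrami. A node-capacitated Okamura--Seymour theorem. \emph{Math. Program.} 153, 2015. arXiv:1209.2744.

\bibitem[LS09]{LS09} J.~R. Lee and A.~Sidiropoulos. On the geometry of graphs with a forbidden minor. \emph{STOC}, 2009.

\bibitem[LS10]{LS10} J.~R. Lee and A.~Sidiropoulos. Genus and the geometry of the cut graph. \emph{SODA}, 2010.

\bibitem[LLR95]{LLR95} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. \emph{Combinatorica} 15, 1995.

\bibitem[MT01]{MT01} B.~Mohar and C.~Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.

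\bibitem[NY18]{NY18} A.~Naor and R.~Young. Vertical perimeter versus horizontal perimeter. \emph{Ann. of Math.} 188, 2018.

\bibitem[Ope26a]{OAIa} OpenAI. Planar graph metrics embed into $L_1$ with constant distortion. Preprint, github.com/openai/math, September 2026.

\bibitem[Ope26b]{OAIb} OpenAI. Near-square-root logarithmic integrality gaps for uniform sparsest cut. Preprint, github.com/openai/math, September 2026.

\bibitem[R\"ac08]{Rac08} H.~R\"acke. Optimal hierarchical decompositions for congestion minimization in networks. \emph{STOC}, 2008.

\bibitem[Rao99]{Rao99} S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. \emph{SoCG}, 1999.

\bibitem[Sid10]{Sid10} A.~Sidiropoulos. Optimal stochastic planarization. \emph{FOCS}, 2010. arXiv:1004.1666.

\bibitem[TV93]{TV93} \'E.~Tardos and V.~Vazirani. Improved bounds for the max-flow min-multicut ratio for planar and $K_{r,r}$-free graphs. \emph{Inform. Process. Lett.} 47, 1993.

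\end{thebibliography}

\end{document}
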